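\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\am}{\mathsf a}
\newcommand{\av}[1]{\langle #1\rangle}

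\begin{document}

\title{\bf Large infinite dimensional tori for\\ quasi-linear perturbations of KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider an arbitrary smooth, small, quasi-linear Hamiltonian perturbation of the periodic KdV equation. We prove that most of the KAM tori which continue a family of finite gap solutions, of any size, are limits of non-resonant invariant tori of infinite dimension. These carry smooth almost periodic solutions which are not quasi-periodic. The equation has no external parameters, and the perturbation need not be analytic, translation invariant or non-degenerate.

\tableofcontents

\section{Introduction}

The phase space of the Korteweg-de Vries equation
\begin{equation}\label{kdv}
\pa_tu=-\pa_x^3u+6u\pa_xu,\qquad x\in\T:=\R/2\pi\Z,
\end{equation}
is a union of invariant tori \cite{KP}. Those of finite dimension, filled by the finite gap solutions, are exceptional: a typical solution is almost periodic and moves on a torus of infinite dimension. Most finite gap tori survive small Hamiltonian perturbations. This was proved by Kuksin \cite{Ku} and Kappeler-P\"oschel \cite{KP} in the semilinear case, and by Berti-Kappeler-Montalto \cite{BKM} in the quasi-linear case. In these theorems the admissible size of the perturbation depends on the number of gaps. For a given equation they therefore say nothing about tori of very large or infinite dimension. Our purpose is to construct such tori, for all the equations considered in \cite{BKM}.

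These equations are
\begin{equation}\label{eq}
\pa_tu=X_\e(u):=\pa_x\nabla H_\e(u),\qquad H_\e(u):=\int\mathsf F(x,u,u_x)\,dx,\qquad
\mathsf F:=\tfrac12u_x^2+u^3+\e f(x,u,u_x),
\end{equation}
where $\int$ is the average over $\T$. The perturbation contains three derivatives of $u$, like the linear part. The phase space is the space $C_0^\infty$ of real smooth functions on $\T$ with zero average. (The period in \cite{BKM} is $1$; the two settings differ by a scaling.)

\smallskip\noindent{\em Finite gap potentials.}
Let $\bS_+$ be a set of $d\ge1$ positive integers. The potentials whose open gaps are indexed by $\bS_+$ are parametrized by angles and actions, $q(\ph,x;\nu)$ with $\ph\in\T^d$, $\nu\in\R^d_{>0}$. The corresponding solutions of \eqref{kdv} are $q(\ph-\om^{kdv}(\nu)t,x;\nu)$.

\begin{theorem}\label{main}
Let $f\in C^\infty(\T\times\R^2,\R)$ and let $\Xi\subset\R^d_{>0}$ be compact. There exist $\e_0>0$ and measurable sets $\Xi_\e\subset\Xi$, $0<\e<\e_0$, with $\lim_{\e\to0}|\Xi\setminus\Xi_\e|=0$, such that the following holds for every $\nu\in\Xi_\e$.
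\begin{itemize}
\item[(i)] Equation \eqref{eq} has an embedded, linearly stable invariant torus $u_\e\in C^\infty(\T^d,C_0^\infty)$ with Diophantine frequency vector $\om_\e$. As $\e\to0$ one has $u_\e-q(\cdot\,;\nu)\to0$ in every $C^s$ and $\om_\e+\om^{kdv}(\nu)\to0$, uniformly in $\nu\in\Xi_\e$.
\item[(ii)] For every $s\in\N$ and $\delta>0$ there are a continuous injective map $u_\infty:\T^d\times\T^\N\to C_0^\infty$ and a rationally independent sequence $\om_\infty\in\R^d\times\R^\N$ such that
$$t\mapsto u_\infty\big((\ph,\theta)+\om_\infty t\big)\quad\text{solves \eqref{eq}},\qquad \|u_\infty(\ph,\theta)-u_\e(\ph)\|_{C^s(\T)}\le\delta,$$
for all $(\ph,\theta)\in\T^d\times\T^\N$.
\item[(iii)] For every $n\ge1$, statement (ii) also holds with $\T^n$ in place of $\T^\N$, and with a torus which is smooth and linearly stable.
\end{itemize}
\end{theorem}

Here $\T^\N$ has the product topology. Linear stability means that a quasi-periodic change of variables and of time reduces the linearized equation to $\dot z=Dz$, where $D$ is the direct sum of a nilpotent matrix, acting on the angle and action directions, and of a diagonal operator with imaginary entries. Two remarks are in order.
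\begin{description}
\item[(R1)] The solutions in (ii) are almost periodic with infinitely many independent basic frequencies, so they are not quasi-periodic. The threshold $\e_0$ does not depend on $n,s,\delta$.
\item[(R2)] The new angles come from normal modes $j_1<j_2<\cdots$. These can be taken in any prescribed infinite set of positive integers, but each has to be large in terms of the previous choices. Thus our tori are not full dimensional, and we do not decide whether \eqref{eq} has Lagrangian tori. We give no quantitative bounds on the modes $j_n$ or on their amplitudes.
\end{description}

The result compares with earlier work as follows.
\begin{enumerate}
\item With a fixed Sobolev regularity in place of $C^\infty$, part (i) is the main theorem of \cite{BKM}. We give another proof, because the rest of the argument needs more information on these tori. Parts (ii) and (iii) are the new statements.
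\item Infinite dimensional tori were first found for PDEs with infinitely many external parameters, see e.g.\ P\"oschel \cite{Po} and Bourgain \cite{Bo}. For a quasi-linear Airy equation with almost periodic forcing see Corsi-Montalto-Procesi \cite{CMP}. Without external parameters, Berti-Biasco \cite{BB} obtained finite chains of tori of increasing dimension, and Bernier-Gr\'ebert-Robert \cite{BGR} obtained infinite dimensional tori for NLS. For NLS, Bernier-Procesi \cite{BP} have since constructed Lagrangian tori.
\item The closest results are those of Wu-Yuan \cite{WY} for $u_t=-u_{xxx}+\pa_x(2u^3+u^5)$ and of Huang \cite{Hu} for generalized Benjamin-Ono equations. Their tori have sparse support, as do ours. The papers \cite{BGR,BP,WY,Hu} treat analytic, translation invariant, semilinear equations, and their tori are close to an equilibrium. To our knowledge, Theorem \ref{main} is the first result of this kind for autonomous quasi-linear perturbations, and the first near solutions of arbitrary size.
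\end{enumerate}

\noindent{\em Ideas of the proof.}
We add one frequency at a time, as in \cite{Po,BGR}, and as in \cite{Hu} each new mode $j$ is chosen very high. The twist of this mode contains terms such as $\e j^6$ and is not close to that of KdV. We therefore do not use it to control small divisors. Instead we use the dependence of the Floquet exponents
$$\mu_k\sim m_3k^3+m_1k+m_{-1}k^{-1}+\cdots$$
on the parameters which are already present, through a non-degeneracy condition of R\"ussmann type \cite{Ru}. If the functions $m_q$ span at least three dimensions modulo the tangential frequencies, then opening a high mode is a regular perturbation problem, and no Birkhoff normal form is needed.

The new frequency uses up one of these three dimensions, and the main point is to recover it. We attach to each torus a number $\kappa$, which compares the self-interaction of a high mode with its interaction with a much higher one. This number is continuous, it equals $-6$ for KdV, and it is unchanged when an angle is added with zero amplitude. We show that if the lost dimension is not recovered, then $\kappa=0$.

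The analytic tool is a single Nash-Moser theorem in which the torus and the reduction of the linearized equation are both unknowns. It uses the changes of space and time of Baldi-Berti-Montalto \cite{BBM}, the counterterm of Berti-Bolle \cite{BBo}, and approximate inverses in the sense of Zehnder \cite{Ze}.

\smallskip\noindent{\em Notation.}
We write $\pa_\om=\om\cdot\pa_\ph$ and $e_k=e^{\ii kx}$. The average over all variables is $\av h$, and $(h,g)=\av{hg}$ is bilinear. The operator $\pa_x^{-1}$ acts on functions with zero $x$-average. We omit the index $\e$ when it is fixed.

\section{Preliminaries}

\subsection{Function spaces and linear operators}

For functions on $\T^d\times\T$ put $\|h\|_s=\sum(1+|\ell|+|k|)^s|h_{\ell,k}|$. We identify a $\ph$-dependent operator on functions of zero average with its matrix $U_{kk'}(\ph)=\sum_\ell U_{kk'}(\ell)e^{\ii\ell\cdot\ph}$, $k,k'\ne0$. Let $\varpi_{kk}=1$ and $\varpi_{kk'}=\max(|k|,|k'|)$ for $k\ne k'$, and put
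$$|U|_s^{\pm}=\sum_{\ell,h}(1+|\ell|+|h|)^s\sup_{k-k'=h}\varpi_{kk'}^{\pm1}|U_{kk'}(\ell)| .$$
Let $\cU$, respectively $\cR$, be the space of real operators for which all the norms $|\cdot|_s^+$, respectively $|\cdot|_s^-$, are finite. In both spaces the diagonal has order $0$. The off-diagonal part has order $-1$ in $\cU$ and order $1$ in $\cR$. Since $\varpi$ is symmetric and $\varpi_{kk''}\le\varpi_{kk'}\varpi_{k'k''}$,
$$|UV|^\pm_s+|VU|_s^\pm\lesssim_s|U|_s^+|V|_0^\pm+|U|_0^+|V|_s^\pm .$$
So $\cU$ is an algebra, $\cR$ is a bimodule over it, and by Neumann series inversion is tame near any invertible element of $\cU$. Both spaces act tamely on functions, $\cR$ with the loss of one derivative. Moreover $U\mapsto[\pa_x^3,U]$ is tame from $\cU$ to $\cR$, and $\pa_x\circ c\in\cR$ if $\int c\,dx=0$.

Truncation of the Fourier series in $(\ell,k)$, or in $(\ell,k-k')$, at order $N$ defines smoothing operators $S_N$ with the usual estimates. We use freely that nonlinear differential operators, composition with diffeomorphisms and inversion of diffeomorphisms are smooth tame maps \cite[Part II]{Ha}.

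\subsection{Smooth functions on Cantor sets}

For a smooth function $g$ of $p\in\R^m$ let $|g|_{r,p}=\max_{|\beta|\le r}|\pa^\beta g(p)|$. If $g$ vanishes on a measurable set, then its Taylor series is zero at each density point of that set. We use this constantly.

\begin{lemma}\label{cantor}
(i) Let $B$ be a ball, $r\ge1$, $\|g\|_{C^{r+1}(2B)}\le M$ and $0<\eta\le\theta\le1\le M$. Then
$$\big|\{p\in B:|g(p)|\le\eta,\ |g|_{r,p}\ge\theta\}\big|\le C(r,B)(M/\theta)^m(\eta/\theta)^{1/r}.$$
(ii) Let $g_\sigma$ be a family of smooth functions with weights $|\sigma|\ge1$. Assume that $\#\{|\sigma|\le L\}$ and each $C^r$ norm of $g_\sigma$ grow at most polynomially. Then almost every $p$ has the following property. If in a subfamily no $g_\sigma$ has zero Taylor series at $p$, and if for some $r,n$ all but finitely many members satisfy $|g_\sigma|_{r,p}\ge|\sigma|^{-n}$, then $|g_\sigma(p)|\ge\gamma|\sigma|^{-\tau}$ in this subfamily, for some $\gamma,\tau>0$.

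\noindent(iii) Let $h_k$ be bounded in every $C^r$ and $O(k^{-M})$ uniformly on a set $K$. Then $\pa^\beta h_k(p)=O(k^{|\beta|-M})$ at every density point $p$ of $K$.
\end{lemma}

\begin{proof}
(i) Cover $B$ by $C(M/\theta)^m$ balls of radius $c\theta/M$. On each ball meeting the set, a directional derivative of order $r'\le r$ of ${\rm Re}\,g$ or ${\rm Im}\,g$ has modulus at least $c\theta$. If $r'=0$, this forces $\eta\ge c\theta$, and the bound is trivial. Otherwise use Fubini's theorem and the standard one dimensional sublevel bound $C(\eta/\theta)^{1/r'}$.

(ii) By (i) and the Borel-Cantelli lemma, with $\tau=\tau(r,n)$ large, the bound holds for all but finitely many $\sigma$. Almost every zero of $g_\sigma$ is a density point of its zero set, which deals with the others.

(iii) For large $k$, the Taylor polynomial of $h_k$ of degree $M$ is $O(k^{-M})$ on half of the ball of radius $1/k$ about $p$. After rescaling, the supremum over a set of half measure controls the coefficients of a polynomial of given degree.
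\end{proof}

\section{Reduction of the linearized operator}

\subsection{Reduction up to order one}

At a function $u(\ph,x)$ the linearized operator is
$$\cL=\pa_\om-dX(u)=\pa_\om+\pa_x^2A\pa_x-\pa_xB,\qquad A=\mathsf F_{u_xu_x},\quad B=\mathsf F_{uu}-\pa_x\mathsf F_{uu_x}.$$
The operator $\pa_x^{-1}\cL$ is symmetric. Assume $A>0$. Given real functions $\alpha(\ph),b(\ph)$ and real constants $m_3,m_1$, put
\begin{gather*}
\mathsf m=\Big(\int A^{-1/3}dx\Big)^{-3},\qquad Y=x+b+\pa_x^{-1}\big((\mathsf m/A)^{1/3}-1\big),\qquad\rho=1+\pa_\om\alpha,\\
c=\pa_\om Y+(AY_{xx})_x-BY_x,\qquad \cF_2=\mathsf m-m_3\rho,\qquad\cF_3=\int cY_x\,dx+m_1\rho .
\end{gather*}
If $\rho>0$, then $\Phi(\ph,x)=(\ph+\alpha(\ph)\om,Y)=(\vartheta,y)$ is a diffeomorphism, and $d\vartheta=\rho\,d\ph$. Define $c^\perp(\vartheta,y)$ by $c^\perp\circ\Phi=\rho^{-1}(c-\int cY_xdx)$. It has zero $y$-average. Since $AY_x^3=\mathsf m$ does not depend on $x$, the chain rule gives, for $\phi=G\circ\Phi$,
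\begin{equation}\label{chain}
\pa_\om\phi+(A\phi_{xx})_x-B\phi_x=\rho\,(\pa_\om G)\circ\Phi+\mathsf m\,G_{yyy}\circ\Phi+c\,G_y\circ\Phi .
\end{equation}
Let $\cB g=Y_x\,g\circ\Phi$, an operator which preserves zero averages. Differentiating \eqref{chain} in $x$ we get
\begin{equation}\label{conj}
\cL\cB=\rho\cB\cL'+\cF_2\cB\pa_y^3+\cF_3\cB\pa_y,\qquad\cL'=\pa_\om-D^\circ+\pa_y\circ c^\perp,\quad D^\circ=-m_3\pa_y^3+m_1\pa_y .
\end{equation}

\subsection{Reduced tori}

Let $\bS\subset\Z\setminus\{0\}$ be a symmetric set with $2d$ elements, and let $\bS^\perp$ be its complement in $\Z\setminus\{0\}$. Let $R\in\cR$ be constant and {\em block diagonal}: its non-zero entries lie on the diagonal or in $\bS\times\bS$. Then
$$D:=D^\circ+R=D_\bS\oplus{\rm diag}_{k\in\bS^\perp}(\ii\mu_k),\qquad\mu_k=m_3k^3+m_1k+O(1).$$
For $U\in\cU$ put
$$\cF_4=\cL'U-U(\pa_\om-D)=(\pa_\om U)-[D^\circ,U]+\pa_yc^\perp U+UR\in\cR,\qquad\cW=\cB U .$$

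We index the small divisors by $\sigma=(\ell,k,k')$, with $\ell\in\Z^d$ and $k,k'\in\bS^\perp\cup\{0,\bS\}$. We omit the triples with $k=k'\in\bS^\perp$, and those with $\ell=0$ and $k,k'\in\{0,\bS\}$. With $D_0=0$ and $D_k=\ii\mu_k$, let
\begin{gather*}
\Delta_\sigma\Psi=\ii\om\cdot\ell\,\Psi-D_k\Psi+\Psi D_{k'},\qquad\delta_\sigma=\det\Delta_\sigma,\\
g_\sigma=\om\cdot\ell-\mu_k+\mu_{k'},\qquad|\sigma|=1+|\ell|+|k^3-k'^3| .
\end{gather*}
In the second line the symbol $\bS$ counts as $0$, and $\mu_0=0$. Thus $\Delta_\sigma=\ii g_\sigma+E_\sigma$, where $E_\sigma$ is one of four matrices built from $D_\bS$, of size at most $n_0=4d^2$. For $k\ne k'$ we have $|k^3-k'^3|\ge\frac12(k^2+k'^2)$. Hence $\#\{|\sigma|\le L\}\le CL^{d+1}$. Also
\begin{equation}\label{gsig}
g_\sigma=\om\cdot\ell-m_3(k^3-k'^3)+O(|\sigma|^{1/3}).
\end{equation}
If $m_3>0$, there is $C_0$ such that the bound
\begin{equation}\label{inv}
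\|\Delta_\sigma^{-1}\|\le C(1+|\ell|)^{\tau+n_0}|\sigma|^{-1}
\end{equation}
holds automatically when $|k^3-k'^3|\ge C_0(1+|\ell|)$. For the other indices it follows from Cramer's rule as soon as
\begin{equation}\label{dc}
|\delta_\sigma|\ge\gamma|\sigma|^{-\tau}.
\end{equation}

\begin{definition}
The collection $(u,\om,\alpha,b,m_3,m_1,U,R)$ is a {\em reduced torus} if $\pa_\om u=X(u)$, $A>0$, $\rho>0$, $\cF_2=\cF_3=\cF_4=0$, the operator $U$ is invertible in $\cU$, and
\begin{equation}\label{open}
\inf_{k\in\bS^\perp}\big|k\,(\overline{Ue_k},\pa_y^{-1}Ue_k)\big|>0,\qquad\limsup_{k\to\infty}\,\sup_\vartheta|U_{kk}(\vartheta)-1|<1 .
\end{equation}
It is {\em Diophantine} if \eqref{dc} holds for all $\sigma$, with some $\gamma,\tau>0$.
\end{definition}

The conditions \eqref{open} are open in $U\in\cU$. For a reduced torus and any constant $\mu$,
\begin{equation}\label{red}
(\cL+\ii\mu)\,e^{\ii\mu\alpha}\cW=e^{\ii\mu\alpha}\rho\,\cW(\pa_\om-D+\ii\mu).
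\end{equation}
In particular $\psi_k=e^{\ii\mu_k\alpha}\cW e_k$ solves $(\cL+\ii\mu_k)\psi_k=0$. Let $\Pi'h\in\C^\bS$ be the $\bS$-component of the $\vartheta$-average of $\cW^{-1}h$, and let $\Pi h=\Pi'(h/\rho)$. Then $\Pi\cL=-D_\bS\Pi'$.

\begin{lemma}\label{block}
Consider a Diophantine reduced torus. Let $t_1,\dots,t_d$ be real, linearly independent functions with $\cL t_i=0$ and $(t_i,\pa_x^{-1}t_{i'})=0$ for all $i,i'$. Then the exponents $\mu_k=-\mu_{-k}$ are real, $D_\bS^2=0$, and the vectors $\Pi t_i$, $\Pi\pa_x^{-1}t_i$ form a basis of $\C^\bS$.
\end{lemma}

\begin{proof}
Apply $\pa_y^{-1}$ to $(\cL'+\ii\mu_k)Ue_k=0$ and pair with $\overline{Ue_k}$. Since $\pa_y^{-1}\cL'$ and $\ii\pa_y^{-1}$ are Hermitian, \eqref{open} shows that $\mu_k$ is real. It is odd in $k$ because $D$ is real.

By \eqref{red} and \eqref{inv}, $\cW^{-1}t_i$ is a constant vector of $\C^\bS$. It equals $\Pi t_i$, because $1/\rho$ has $\vartheta$-average one, and $D_\bS\Pi t_i=0$. By the same formulas the range of $\cL$ is $\{g:\Pi g\in{\rm im}\,D_\bS\}$. The functional $g\mapsto(g,\pa_x^{-1}t_i)$ vanishes on this range. So it has the form $l_i\circ\Pi$, with $l_iD_\bS=0$. Now $l_i(\Pi t_{i'})=0$, while $l_i(\Pi\pa_x^{-1}t_{i'})$ is an invertible Gram matrix. This gives the basis. It also gives ${\rm im}\,D_\bS\subset\bigcap\ker l_i={\rm span}(\Pi t_i)\subset\ker D_\bS$.
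\end{proof}

If $u:\T^d\to C_0^\infty$ is an embedding, the lemma applies with $t_i=\pa_{\ph_i}u$; the orthogonality follows by integration by parts. Such a torus is therefore linearly stable.

\subsection{Asymptotics of the Floquet solutions}

Consider a Diophantine reduced torus with real exponents. Put
$$L^\mu=(\cL+\ii\mu)\pa_x,\qquad\Theta_k=(m_3k^3+m_1k)\alpha+kY .$$
The transpose of the differential operator $L^\mu$ is $L^{-\mu}$. Let $\mathcal M$ be the space of formal series $e^{\ii\Theta_k}\sum_{q\le n}k^qa_q(\ph,x)$, $n\in\Z$, with smooth coefficients. Differential operators act on it in the obvious way.

\begin{lemma}\label{wkb}
(i) There is a unique series $\mu(k)=\sum_{q\le3}m_qk^q$, with the given $m_3,m_1$ and with $m_2=m_0=0$, for which $L^{\mu(k)}\phi(k)=0$ has a solution $\phi(k)=e^{\ii\Theta_k}(1+O(k^{-1}))\in\mathcal M$. With the normalization fixed in the proof, $\overline{\phi(k)}=\phi(-k)$ and $\mu(-k)=-\mu(k)$.

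\noindent(ii) For $j\in\bS^\perp$ the operator $L^{\mu(k)+\mu_j}$ is bijective on $\mathcal M$. If $g$ has degree at most $n$, then each norm of each coefficient of $(L^{\mu(k)+\mu_j})^{-1}g$ is bounded by $C|j|^C$ times finitely many norms of coefficients of $g$. Here $C$ and these norms depend on $n$, but not on $j$ or $g$.

\noindent(iii) As $k\to\infty$, $\mu_k$ has the asymptotic expansion $\mu(k)$, uniformly on compact families with fixed $\gamma,\tau$. For a suitable constant multiple $\phi_k$ of $\pa_x^{-1}\psi_k$, the function $e^{-\ii\Theta_k}\phi_k$ has the asymptotic expansion $e^{-\ii\Theta_k}\phi(k)$ in $C^\infty$.
\end{lemma}

\begin{proof}
Write $\phi=e^{\ii\mu\alpha}(e^{\ii ky}\am)\circ\Phi$ and $\tilde\mu=\mu-m_3k^3-m_1k$. By \eqref{chain}, $L^\mu\phi=e^{\ii\mu\alpha}\rho\,\cB\pa_y(e^{\ii ky}\mathcal K\am)$, where
$$\mathcal K=-3m_3k^2\pa_y+\ii k(3m_3\pa_y^2+c^\perp)+m_3\pa_y^3+(c^\perp-m_1)\pa_y+\pa_\om+\ii\tilde\mu .$$
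Since $\ii k+\pa_y$ is invertible on formal series, it suffices to study $\mathcal K\am=g$. Let $\am^0$ be the $y$-average of $\am$. The part of the equation with zero average gives
$$\am-\am^0=\frac{\ii}{3m_3k}(\pa_y^{-1}c^\perp)\am^0+O(k^{-2})\am^0+O(k^{-2})g,$$
where $O(k^{-n})$ denotes a series of operators starting at that order. Insert this in the averaged equation. As $\int c^\perp\pa_y^{-1}c^\perp dy=0$, we obtain
\begin{equation}\label{transport}
\big(\pa_\om+\ii\tilde\mu+O(k^{-1})\big)\am^0=g^0+O(k^{-1})g .
\end{equation}
For (i) take $g=0$ and normalize by $\av{\am^0}=1$. At order $k^q$, $q\le-1$, the average of \eqref{transport} determines $m_q$, and inverting $\pa_\om$ determines the coefficient of $\am^0$. The symmetry follows from uniqueness, and from (iii) the $m_q$ are real. For (ii) we have $\tilde\mu=\mu_j+O(k^{-1})$. We solve \eqref{transport} recursively by inverting $\pa_\om+\ii\mu_j$, using \eqref{dc}. Every step costs at most a power of $j$.

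(iii) Truncate $\am$ and $\mu(k)$ at order $k^{-M}$. Call the truncated exponent $\mu^M$, and let $z=U^{-1}\pa_y(e^{\ii ky}\am)$. Then $\|(\pa_\om-D+\ii\mu^M)z\|_s=O(k^{C_s-M})$, with $C_s$ independent of $M$. Since $U_{kk}(U^{-1})_{kk}=1+O(k^{-2})$, condition \eqref{open} shows that the Fourier coefficient $z_{0,k}=\ii k\av{(U^{-1})_{kk}}+O(1)$ has modulus at least $ck$. The $(0,k)$ component of the equation gives $\mu_k-\mu^M=O(k^{C-M})$. Replacing $\mu^M$ by $\mu_k$ and using \eqref{inv} on the other components, we get $\|z-z_{0,k}e_k\|_s=O(k^{C_s'-M})$. Now let $M\to\infty$ slowly with $k$. The $x$-average of a truncation of $\phi(k)$ is $O(k^{-\infty})$ by non-stationary phase, so we may apply $\pa_x^{-1}$.
\end{proof}

\subsection{A twist invariant}\label{sec:kappa}

For $n=2,3$ let $\cX_n(\phi_1,\dots,\phi_n)=-d^nX(u)[\pa_x\phi_1,\dots,\pa_x\phi_n]$. The form $(\cX_n(\phi_1,\dots,\phi_n),\phi_{n+1})$ is the average of $d^{n+1}H(u)[\pa_x\phi_1,\dots,\pa_x\phi_{n+1}]$, so it is symmetric.

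Treat $k,j$ as independent variables. We use formal series $\sum_{n\le n'}a_n$, where $a_n$ is a homogeneous element of degree $n$ of $C^\infty(\T^d\times\T)[k^{\pm1},j^{\pm1},(k+j)^{-1}]$. From $m_3\rho=\mathsf m=AY_x^3$ we find
\begin{equation}\label{P}
P:=e^{-\ii(\Theta_k+\Theta_j)}L^{\mu(k)+\mu(j)}e^{\ii(\Theta_k+\Theta_j)}=3\,\mathsf mY_x\,kj(k+j)^2+P' .
\end{equation}
Here $P'$ is a series of differential operators of total degree at most $3$, and of degree at most $3$ in $k$. So $P$ is invertible on our series. The series
$$Q=e^{-\ii(\Theta_k+\Theta_j)}\cX_2(\phi(k),\phi(j))$$
has total degree at most $6$. Its terms have degree at most $4$ in $k$, and hence those of $P^{-1}Q$ have degree at most $1$ in $k$. Define the scalar series
\begin{gather*}
T(k,j)=-(\overline Q,P^{-1}Q),\qquad C(k,j)=\big(\cX_3(\phi(k),\phi(j),\phi(-j)),\phi(-k)\big),\\
Z(k,j)=C(k,j)+T(k,j)+T(k,-j),\qquad Z'(j)=\tfrac12\big(C(j,j)+T(j,j)\big).
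\end{gather*}
They have degree at most $8$. Let $Z_2,Z_2'$ be the homogeneous components of degree $2$. Only boundedly many steps of the inversion of $P$ contribute to them. So there is an absolute integer $n_1$ such that $(kj(k^2-j^2))^{n_1}Z_2$ is a polynomial. Expand $Z_2=\sum_qz_qk^qj^{2-q}$ for $|k|>|j|$, and set
\begin{equation}\label{kappa}
\kappa:=Z_2'(1)-\sum_{|q|\le n_1+2}z_q .
\end{equation}
If the expansion is finite, then $Z_2$ is a Laurent polynomial and $(kj)^{n_1}Z_2$ is a polynomial. Therefore:
\begin{equation}\label{finite}
\text{if only finitely many $z_q$ are non-zero, then }\kappa=Z_2'(1)-\sum_qz_q .
\end{equation}

\subsection{Admissible families}

Let $(u,\om,\alpha,b,m_3,m_1,U,R)$ depend smoothly on $p$ in an open subset of $\R^m$. Suppose it is a Diophantine reduced torus, with fixed $\gamma,\tau$, for $p$ in a compact set $K$. In the recursion of Lemma \ref{wkb}(i), multiply $(\ii\om\cdot\ell)^{-1}$ by a smooth cutoff which equals one where \eqref{dc} holds for $\sigma=(\ell,0,0)$, and vanishes where it fails with $\gamma/2$. This extends $m_q$, the coefficients of $\phi(k)$, and $\kappa$ from $K$ to smooth functions of $p$. We fix such extensions. For $p\in K$ let
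$$V={\rm span}(\om_1,\dots,\om_d),\qquad W=V+{\rm span}(m_q:q\le3),$$
where functions are identified with their {\em Taylor series at $p$}.

\begin{definition}\label{adm}
The family is {\em admissible} if $K$ has positive measure and, for all $p\in K$, $u$ is an embedding and
$$\text{\rm(N1)}\ \ \dim(V+\R m_3)=d+1,\qquad\text{\rm(N2)}\ \ \dim W\ge d+3,\qquad\text{\rm(N3)}\ \ \kappa\ne0 .$$
\end{definition}

Each condition is witnessed by finitely many derivatives, so it is open in $p$. We record two consequences. Since \eqref{gsig} can be differentiated in $p$, (N1) gives an $r\ge1$ such that, locally in $p$,
\begin{equation}\label{transv}
|g_\sigma|_{r,p}\ge c|\sigma|\qquad\text{for all large }|\sigma| .
\end{equation}
By Lemmas \ref{wkb}(iii) and \ref{cantor}(iii), at every density point $p$ of $K$,
\begin{equation}\label{jets}
\pa^\beta\mu_k(p)\sim\sum_qk^q\,\pa^\beta m_q(p)\qquad(k\to\infty)\quad\text{for every }\beta .
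\end{equation}

\section{Integrable features of KdV}

In this section $\e=0$ and $\bS=\bS_+\cup(-\bS_+)$. Let $\om_k^{kdv}(\nu)$, $k\in\bS^\perp$, be the normal frequencies. We use the following known facts.

\begin{theorem}\label{known}
(a) {\rm(\cite{KP}; see \cite[Theorem 3.1, Lemma 3.9]{BKM})} The map $(\ph,\nu)\mapsto q(\ph,\cdot\,;\nu)\in H^s$ is analytic for every $s$. It extends continuously to $\nu\in\R^d_{\ge0}$, where $\nu_n=0$ means that the $n$th gap is closed. The functions $\det\pa_\nu\om^{kdv}$, $\om^{kdv}\cdot\ell+\om_k^{kdv}$ and $\om^{kdv}\cdot\ell+\om_k^{kdv}-\om_{k'}^{kdv}$, with $k,k'\in\bS^\perp$ and $(\ell,k,k')\ne(0,k,k)$, are analytic and not identically zero on $\R^d_{>0}$.

\noindent(b) {\rm(\cite{KM}; see \cite[Theorem 3.2, Corollary 3.4]{BKM})} For $\nu$ in a ball with closure in $\R^d_{>0}$ there are canonical coordinates $u=\Psi_\nu(\ph,I,z)$, smooth in all variables, for small $I\in\R^d$ and small $z$ with Fourier support in $\bS^\perp$. One has $\Psi_\nu(\ph,I,0)=q(\ph,\cdot\,;\nu+I)$ and, up to a constant and terms of order three in $(I,z)$,
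$$H_0\circ\Psi_\nu=\om^{kdv}\cdot I+\tfrac12\pa_\nu\om^{kdv}I\cdot I+\tfrac12\sum_{k\in\bS^\perp}k^{-1}\om_k^{kdv}|z_k|^2 .$$
For every $M$, $d_z\Psi_\nu(\ph,0,0)={\rm Id}+\sum_{n=1}^Ma_{-n}\pa_x^{-n}+R_M$. The functions $a_{-n}(\ph,x;\nu)$ are smooth, and $R_M$ is a smooth function of $(\ph,\nu)$ with values in the bounded operators $H^{-s}\to H^{M+1-s}$, for $0\le s\le M+1$.
\end{theorem}

\begin{proposition}\label{base}
Locally in $\nu$, the functions $u=q(\cdot\,;\nu)$ and $\om=-\om^{kdv}(\nu)$ belong to a smooth family of reduced tori, which is Diophantine for almost every $\nu$. At the Diophantine points $\kappa=-6$, and the $m_q$ coincide with analytic functions of $\nu$ for which (N1) and (N2) hold everywhere.
\end{proposition}

\begin{proof}
{\sc Reduction.} Take $\alpha=b=m_1=0$ and $m_3=1$. Then $\cB={\rm Id}$ and $\cF_2=\cF_3=0$. Let $U=d\Psi_\nu(\ph,0,0)$, where the $(\ph,I)$ directions are identified with the real functions with Fourier support in $\bS$. The entries of $R_M$ and of its derivatives are $O(\max(|k|,|k'|)^{-M-1})$, and $M$ is arbitrary. So $U\in\cU$ depends smoothly on $\nu$, and $U_{kk}\to1$. Since $U$ is symplectic, the first quantity in \eqref{open} equals one. Also $U^{-1}$ is the product of $U^\top\pa_x^{-1}$ with a constant operator equal to $\pa_x$ on $\bS^\perp$, so it lies in $\cU$. The normal form gives $\cF_4=0$ with $\mu_k=\om_k^{kdv}$ and $D_\bS^2=0$. The equation $\cF_4=0$ shows that $R\in\cR$ is smooth in $\nu$.

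Condition (N1) holds because $\det\pa_\nu\om\not\equiv0$. Each $\delta_\sigma$ is a power of $\ii g_\sigma$. So the Diophantine property follows from Theorem \ref{known}(a), \eqref{transv} and Lemma \ref{cantor}(ii).

\smallskip\noindent{\sc The invariant.} Here $\cX_3=0$ and $\cX_2(\phi,\phi')=-6\pa_x(\phi_x\phi'_x)$. The leading term of $Q$ is $6\ii kj(k+j)$. By \eqref{P}, $T=-12kj$ plus terms of lower degree. Thus $Z_2=0$, $Z_2'=-6j^2$ and $\kappa=-6$.

\smallskip\noindent{\sc Proof of (N2).} If $y$ solves the Lax system $-y_{xx}+uy=Ey$, $y_t=(4E+2u)y_x-u_xy$, then $\phi=y^2$ solves $\phi_t+\phi_{xxx}-6u\phi_x=0$. Let $\chi=\ii E^{1/2}+O(E^{-1/2})$ be the formal solution of $\chi_x+\chi^2=u-E$. Its coefficients are differential polynomials in $u$, and $\chi_t=((4E+2u)\chi-u_x)_x$. For Diophantine $\om$ we can therefore integrate the equations $(\log y)_x=\chi$, $(\log y)_t=(4E+2u)\chi-u_x$. Using $\int u\,dx=0$, we find $y^2=e^{\ii kx+\ii\mu t}(1+O(k^{-1}))$ with quasi-periodic coefficients, where
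\begin{equation}\label{lax}
\ii k=2\av\chi,\qquad\ii\mu=2\av{(4E+2u)\chi}=\ii k^3+O(k^{-1}).
\end{equation}
By Lemma \ref{wkb}(i), $\mu=\mu(k)$. So each $m_q$ is a universal polynomial in averages of differential polynomials of $u$. It is analytic on $\R^d_{>0}$ and continuous on $\R^d_{\ge0}$. It now suffices to show that the $m_q$ span an infinite dimensional space on one coordinate axis.

Fix $n\in\bS_+$ and consider the Weierstrass functions of the lattice $\frac{2\pi}n(\Z+\ii t\Z)$, $t>0$, with Eisenstein series $G_2,G_4,G_6$. Let $x'=x+\ii\pi t/n$. The Lam\'e potential $u=2\wp(x')+2G_2$ has zero average, and only its $n$th gap is open. Its torus is the circle of its translates. With $E=2G_2-\wp(z)$,
$$\chi=\zeta(x'+z)-\zeta(x')-\zeta(z)=\frac{\wp'(x')-\wp'(z)}{2(\wp(x')-\wp(z))} .$$
Put $s=\zeta(z)-G_2z$. Then $\av\chi=-s$, and \eqref{lax} becomes $\ii k=-2s$, $\ii\mu=-4\wp'(z)-24G_2s$. Eliminating $z$ near $0$, we see that $m_q$ is a polynomial in $G_2,G_4,G_6$, homogeneous of weight $3-q$.

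If we set $G_4=G_6=0$ in these polynomials, we get $s=z^{-1}-G_2z$ and $\ii\mu=8s^3+8G_2^3z^3$. The substitution $z\mapsto-1/(G_2z)$ fixes $s$ but not $z^3$. So $z^3$ is not a Laurent polynomial in $s$, and infinitely many of the polynomials $m_q$ are non-zero. They have distinct weights, and $G_2,G_4,G_6$ are algebraically independent functions of $t$ \cite[\S5]{Za}. Hence they are linearly independent.
\end{proof}

\section{Nash-Moser theorem}

We treat two problems at once. Each has a parameter $p\in\R^m$, a compact set $K$, a small parameter $a$, a number $d'$ of angles, and an equation $G=0$. The unknowns $v:\T^{d'}\to C_0^\infty$ and $\xi\in\R^{d'}$ determine a torus $u$ with frequency vector $\Omega$.

\smallskip\noindent{\bf(A) Perturbation of KdV.} Here $p=\nu$ lies in a closed ball $K$, $a=\e$, $d'=d$, and
$$u=v,\qquad\Omega=\xi,\qquad G=\pa_\Omega v-X_a(v).$$
The initial data are those of Proposition \ref{base}.

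\smallskip\noindent{\bf(B) Opening a mode.} Here $\e$ is fixed. We are given an admissible family $(u_0,\om,\dots)(p)$, $p\in K$, and a positive $j\in\bS^\perp$. The angles are $(\ph,\theta)\in\T^{d+1}$, we write $\xi=(\eta,\lambda)$, and
$$u=u_0+av,\qquad\Omega=(\om+a\eta,\lambda),\qquad G=\pa_\Omega v+\eta\cdot\pa_\ph u_0-\int_0^1dX(u_0+tav)v\,dt .$$
For $p\in K$ we have $aG=\pa_\Omega u-X(u)$. The initial data are $v_0=2{\rm Re}(c_je^{\ii\theta}\psi_j)$, with a constant $c_j\ne0$, and $\xi_0=(0,{\rm Re}\,\mu_j)$. We keep $\alpha,b,m_3,m_1$. We replace $\bS$ by $\bS\cup\{\pm j\}$ and $D_\bS$ by $D_\bS\oplus0$, and we multiply the columns $\pm j$ of $U$ by $e^{\pm\ii\theta}$. For $p\in K$ and $a=0$ this is a reduced torus with $d+1$ angles, and $G=0$.

\smallskip
In both problems $d_vG=\cL$ is the linearized operator at $(u,\Omega)$. The functions $t_i:=\pa_{\xi_i}G$ are $t_i=\pa_{\ph_i}u$ for $i\le d$ and, in (B), $t_{d+1}=\pa_\theta v$. For the initial data with $p\in K$ they satisfy the assumptions of Lemma \ref{block}.

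Fix $p_*\in K$, and mark with a star the initial objects at $p_*$. The full unknown is
$$w=(v,\xi,\zeta,\alpha,b,m_3,m_1,U,R),\qquad\zeta\in\R^{d'}.$$
The system is $\cF=(\cF_0,\dots,\cF_4)=0$, where
$$\cF_0=\Pi'_*(v-v_0(p)),\qquad\cF_1=G-\sum\zeta_i\pa_x^{-1}t_i^*,$$
and $\cF_2,\cF_3,\cF_4$ are formed with $(u,\Omega)$. It is smooth and tame near $(w_*,p_*,0)$. The initial data $w_0(p)$, with $\zeta=0$, satisfy $\cF(w_0(p),p,0)=0$ for $p\in K$. In this section $n_0=4d'^2$.

\begin{theorem}\label{NM}
Let $p_*$ be a density point of $K$. Assume that $w_*=w_0(p_*)$ is Diophantine, and that the Taylor series at $p_*$ of the initial functions $\Omega_1,\dots,\Omega_{d'},m_3$ are linearly independent. Then there are a smooth map $w(p,a)$ near $(p_*,0)$ and a compact set $\cG\subset K\times\R$ such that:
\begin{itemize}
\item[(i)] $w(p,0)=w_0(p)$ for $p\in K$;
\item[(ii)] on $\cG$ we have $\cF=0$ and $\zeta=0$, and $w$ is a Diophantine reduced torus with fixed $\gamma,\tau$;
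\item[(iii)] $\sup_{|a|\le\varrho}\big|\{p:|p-p_*|\le\varrho,\ (p,a)\notin\cG\}\big|=o(\varrho^m)$ as $\varrho\to0$.
\end{itemize}
\end{theorem}

Let $w_*$ satisfy \eqref{dc} with constants $4\gamma,\tau_*$. Let $r\ge1$ be an order at which the Taylor polynomials of $\Omega_i,m_3$ are already independent. We fix $\tau\ge\tau_*$, large in terms of $\tau_*,r,m,d'$ only, as specified in Section \ref{sec:meas}.

\subsection{Approximate inverse}

Let $\mathcal D_N$ be the set where $|\delta_\sigma|>\gamma|\sigma|^{-\tau}$ for all $|\sigma|\le N$. On it \eqref{inv} holds for all $\sigma$ with $|\ell|\le cN$.

\begin{lemma}\label{approx}
There are $s_0,\delta>0$ with the following property. If $\|w-w_*\|_{2s_0}+|p-p_*|+|a|<\delta$, then
$$\|\cF\|_s\lesssim_s1+\|w\|_{s+s_0},\qquad\|d\cF\hat w\|_0\lesssim\|\hat w\|_{s_0},\qquad\|d^2\cF[\hat w,\hat w]\|_0\lesssim\|\hat w\|_{s_0}^2 .$$
On the part of this neighborhood in $\mathcal D_N$, $N$ large, there is a linear operator $T_N$ such that, for all $s\ge0$ and uniformly in $N$,
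\begin{align}
\|T_Ng\|_s&\lesssim_s\|g\|_{s+s_0}+\|w\|_{s+s_0}\|g\|_{s_0},\label{T1}\\
\|d\cF\,T_Ng-g\|_0&\lesssim\|\cF\|_{s_0}\|g\|_{s_0}+C_sN^{-s}\big(\|g\|_{s+s_0}+\|w\|_{s+s_0}\|g\|_{s_0}\big).\label{T2}
\end{align}
It is smooth in $(w,p,a)$. On sets bounded in all norms, each derivative of $T_N\cF$ is bounded by a power of $N$, with a finite loss of derivatives.
\end{lemma}

\begin{proof}
The bounds on $\cF$ express tameness. The system $d\cF\hat w=g$ is triangular. We solve it in three steps, always discarding the Fourier modes $|\ell|>cN$.

{\sc Step 1.} The first two equations are $\Pi_*'\hat v=g_0$ and
$$\cL\hat v+\sum\big(\hat\xi_it_i-\hat\zeta_i\pa_x^{-1}t_i^*\big)=g_1 .$$
Put $\hat v=\cW z$. By \eqref{conj},
\begin{equation}\label{err}
\cL\cW-\rho\cW(\pa_\Omega-D)=\rho\cB\cF_4+(\cF_2\cB\pa_y^3+\cF_3\cB\pa_y)U,
\end{equation}
and we neglect the right-hand side. Let $z_\bS$ be the $\bS$-component of the $\vartheta$-average of $z$. Inverting the operators $\Delta_{(\ell,k,0)}$ expresses the other components of $z$ through $g_1,\hat\xi,\hat\zeta$. There remain $4d'$ real equations for $(z_\bS,\hat\xi,\hat\zeta)$:
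$$\Pi_*'\cW z=g_0,\qquad-D_\bS z_\bS+\sum\big(\hat\xi_i\Pi t_i-\hat\zeta_i\Pi\pa_x^{-1}t_i^*\big)=\Pi g_1 .$$
At $(w_*,p_*,0)$ the first reads $z_\bS=g_0$, so the system is invertible by Lemma \ref{block}. By \eqref{inv} its matrix changes by $O(\delta)$ in the neighborhood, uniformly in $N$. So it stays uniformly invertible.

{\sc Step 2.} Move the terms already determined to the right. The next two equations become
$$m_3\pa_\Omega\hat\alpha+\hat m_3\rho=g_2',\qquad\pa_\Omega\hat b+\hat m_1\rho=g_3' ,$$
and are solved in this order. Since $\av\rho=1$, the averages give $\hat m_3,\hat m_1$. Then we invert $\pa_\Omega$.

{\sc Step 3.} With $\hat U=U\Psi$, the last equation is
$$\cF_4\Psi+U\big((\pa_\Omega\Psi)-[D,\Psi]+\hat R\big)=g_4'\in\cR .$$
We neglect $\cF_4\Psi$. Let $\hat R$ be the block diagonal part of the average of $U^{-1}g_4'$. The remaining blocks of $\Psi$ are obtained by inverting $\Delta_\sigma$, or $\ii\Omega\cdot\ell$ on the diagonal. Outside the diagonal blocks $|\sigma|\ge c\varpi_{kk'}^2$. So by \eqref{inv} this operation maps $\cR$ to $\cU$, with a loss of $\tau+n_0$ derivatives.

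All these operations preserve reality and are tame uniformly in $N$, which gives \eqref{T1}. The error consists of \eqref{err} applied to $z$, of $\cF_4\Psi$, and of the discarded modes. This gives \eqref{T2}. Finally, the derivatives of $\Delta_\sigma$ are $O(|\sigma|)$. Hence those of $\Delta_\sigma^{-1}$ are $O(N^C/|\sigma|)$ for $|\ell|\le cN$, which gives the last assertion.
\end{proof}

\subsection{The Nash-Moser iteration}

Let $N_n=N_0^{(3/2)^n}$, and let $O_0$ be a small open ball about $(p_*,0)$. Starting from $w_0(p)$, define
$$O_{n+1}=\{(p,a)\in O_n:w_n\in\mathcal D_{N_n}\},\qquad h_n=-S_{N_n}T_{N_n}\cF(w_n),\qquad w_{n+1}=w_n+h_n\quad\text{on }O_{n+1}.$$
Put $\epsilon_n=\|\cF(w_n)\|_0$. As long as $w_n$ stays in the neighborhood of Lemma \ref{approx}, we have $1+\|w_{n+1}\|_s\le C_sN_n^{2s_0}(1+\|w_n\|_s)$ for $s\ge2s_0$. Since $N_0\cdots N_{n-1}\le N_n^2$, this yields
$$\|w_n\|_s\le C_s'N_n^{4s_0+1},$$
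with $C_s'$ independent of $N_0\ge2$. The exponent does not depend on $s$. Splitting into low and high frequencies, we get for all $s,s'$
$$\|\cF(w_n)\|_{s_0}\le CN_n^{s_0}\epsilon_n+C_{s'}N_n^{-s'},\qquad\|h_n\|_s\le C_sN_n^s\|\cF(w_n)\|_{s_0}.$$
Taylor's formula and \eqref{T1}, \eqref{T2} then give
\begin{equation}\label{quad}
\epsilon_{n+1}\le CN_n^{4s_0}\epsilon_n^2+C_sN_n^{-s}\qquad\text{for every }s .
\end{equation}
Let $\mathtt a=9s_0+\tau+n_0$. Choose $N_0$ large, and then $O_0$ so small that $\epsilon_0\le N_0^{-\mathtt a}$ and $w_0$ is close to $w_*$. By induction $\epsilon_n\le N_n^{-\mathtt a}$ and $\|h_n\|_{2s_0}\le CN_n^{3s_0-\mathtt a}$, so the iterates do stay in the neighborhood. Moreover, by \eqref{quad}, a bound $\epsilon_n=O(N_n^{-\mathtt a'})$ with $\mathtt a'>8s_0$ improves to the exponent $(4\mathtt a'-8s_0)/3$. Iterating, we find that $\epsilon_n$ and every $\|h_n\|_s$ are $O(N_n^{-\infty})$, uniformly in the parameters.

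Next we consider derivatives in $(p,a)$. We claim that every norm of $\pa^\beta w_n$ on $O_n$, and of $\pa^\beta h_n$ on $O_{n+1}$, is at most $CN_n^C$, with $C$ depending on $\beta$ and on the norm. The $w_n$ are bounded in all norms, and $w_n-w_0$ has frequencies at most $N_n$. Assume the claim for lower orders and let $M_n=\sup\|\pa^\beta w_n\|_0$. The chain rule and Lemma \ref{approx} give $M_{n+1}\le CN_n^C(1+M_n)$. The claim follows, again because $N_0\cdots N_{n-1}\le N_n^2$.

Hence there are decreasing radii $\varrho_n=cN_n^{-C}$ with the following property. For $|\sigma|\le N_n$, the function $\delta_\sigma(w_n)$ varies by at most $\frac\gamma4N_n^{-\tau}$ on any ball of radius $3\varrho_n$ contained in $O_n$. Take also $3\varrho_0$ smaller than half the radius of $O_0$. Let $\chi_n$ be a cutoff, with $0\le\chi_n\le1$ and $\pa^\beta\chi_n=O(\varrho_n^{-|\beta|})$, which equals $1$ at distance at least $3\varrho_n$ from the complement of $O_{n+1}$ and $0$ at distance at most $\varrho_n$. Interpolate on balls of radius $\varrho_n$ between the bound $O(N_n^{-\infty})$ for $h_n$ and the polynomial bounds for its derivatives. All derivatives of $\chi_nh_n$ are then $O(N_n^{-\infty})$. So
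$$w:=w_0+\sum_n\chi_nh_n$$
is smooth. If $p\in K$ and $a=0$, all the $h_n$ which are defined vanish. This proves (i).

Let $\cG$ be the set of $(p,a)$ in the closed ball $\frac12\overline{O_0}$ such that $p\in K$ and $|\delta_\sigma(w)|\ge2\gamma|\sigma|^{-\tau}$ for all $\sigma$. We show by induction that the ball of radius $3\varrho_n$ about a point of $\cG$ lies in $O_{n+1}$. If this holds for smaller indices, then $w-w_n=\sum_{n'\ge n}\chi_{n'}h_{n'}$ at the point. The Lipschitz constant of $\delta_\sigma$ is $O(|\sigma|^{n_0})$. By the choice of $\mathtt a$ and $N_0$ we get $|\delta_\sigma(w_n)|\ge\frac32\gamma|\sigma|^{-\tau}$ for $|\sigma|\le N_n$, and the choice of $\varrho_n$ completes the induction. Thus $w=\lim w_n$ and $\cF(w)=0$ on $\cG$.

For every function $u$ and each angle $\ph_i$, integration by parts and $\av{\pa_{\ph_i}H(u)}=0$ give $(\pa_\Omega u-X(u),\pa_x^{-1}\pa_{\ph_i}u)=0$. Hence $(G,\pa_x^{-1}t_i)=0$ whenever $p\in K$; in (B) the case $a=0$ follows by continuity. The matrix $(\pa_x^{-1}t_{i'}^*,\pa_x^{-1}t_i)$ is close to an invertible Gram matrix. So $\cF_1=0$ forces $\zeta=0$. The remaining requirements on a reduced torus are open, and (ii) follows.

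\subsection{Measure estimates}\label{sec:meas}

Here jets are taken in $p$ only. By (i), the Taylor series of $w(\cdot,0)$ and $w_0$ at $p_*$ agree. So \eqref{transv} holds near $(p_*,0)$. We claim that there is $c>0$ such that, near $(p_*,0)$,
\begin{equation}\label{dettr}
|\delta_\sigma|_{rn_0,p}\ge c\qquad\text{for all large }|\sigma| .
\end{equation}
Otherwise the left-hand side tends to zero along a sequence with $|\sigma|\to\infty$ and $(p,a)\to(p_*,0)$. Since $\delta_\sigma=\det(\ii g_\sigma+E_\sigma)$, the values $g_\sigma(p,a)$ are bounded. By \eqref{transv},
$$\Lambda:=\max_{1\le|\beta|\le r}|\pa^\beta g_\sigma(p,a)|^{1/|\beta|}\ge c|\sigma|^{1/r}\to\infty .$$
All derivatives of $g_\sigma$ are $O(|\sigma|)$. So along a subsequence $p'\mapsto g_\sigma(p+p'/\Lambda,a)$ converges, with all derivatives, to a non-constant polynomial $g$ of degree at most $r$. The rescaled $E_\sigma$ converge to a constant matrix $E$. Then $\det(\ii g+E)$ is a non-zero polynomial of degree at most $rn_0$ whose derivatives up to that order vanish at $0$. This contradiction proves \eqref{dettr}.

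For $|p-p_*|,|a|\le\varrho$ we have $|\delta_\sigma(p,a)-\delta_\sigma(p_*,0)|\le C\varrho|\sigma|^{n_0}$. So the conditions defining $\cG$ hold automatically for $|\sigma|\le L:=c\varrho^{-1/(\tau_*+n_0)}$. By \eqref{dettr} and Lemma \ref{cantor}(i), for each $a$ the other conditions exclude a set of $p$ of measure at most
$$C\sum_{|\sigma|>L}|\sigma|^{mn_0-\tau/(rn_0)}\le CL^{d'+1+mn_0-\tau/(rn_0)} .$$
We fix $\tau$ so large that this is $O(\varrho^{m+1})$. Since $p_*$ is a density point of $K$, (iii) follows. Theorem \ref{NM} is proved.\qed

\section{Opening a new mode}

\begin{proposition}\label{step}
Consider an admissible family with $d$ angles. For almost every $p_*\in K$ and all sufficiently large $j$, Theorem \ref{NM} applies to problem (B). Moreover, every compact subset of $\cG\cap\{a\ne0\}$ which has positive measure and is close enough to $(p_*,0)$ defines an admissible family with $d+1$ angles and parameter $(p,a)$.
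\end{proposition}

Throughout this section $p_*$ is a density point of $K$. The objects $V,W,\cL,\phi(k),\cX_n$ refer to the given family at $p_*$.

\subsection{Non-resonance conditions}

Let $q$ be the largest index with $m_q\notin V+\R m_3$, and $q'$ the largest with $m_{q'}\notin V+\R m_3+\R m_q$. They exist by (N1) and (N2), and $1\ge q>q'$. Choose three linear functionals, depending on finitely many Taylor coefficients, which vanish on $V$ and are dual to $m_3,m_q,m_{q'}$. Let $\mathbf s_k=(s_k,s_k',s_k'')$ be their values on $\mu_k$. Then $\mathbf s_{-k}=-\mathbf s_k$ and $\mathbf s_0=0$. By \eqref{jets}, the three components have full asymptotic expansions, with leading terms $k^3,k^q,k^{q'}$.

\begin{lemma}\label{nonres}
If $j$ is large, then $h\mathbf s_j\ne\mathbf s_k+\mathbf s_{k'}$ for all integers $h\ne0$ and all $k,k'\in\bS^\perp\cup\{0\}$ different from $\pm j$.
\end{lemma}

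\begin{proof}
Interpolate the three sequences by smooth functions whose expansions can be differentiated termwise. (Use Borel's lemma, and correct the $O(k^{-\infty})$ errors with bump functions.) The Wronskians of the first one, two and three functions have no zeros on some half line $[L,\infty)$. By Rolle's theorem, a non-trivial combination has at most two zeros there. So any three vectors $\mathbf s_k$ with distinct $k\ge L$ are linearly independent.

Suppose equality holds. We may assume $h\ge1$ and $|k|\ge|k'|$. The case $|k'|\ge L$ has just been excluded. If $|k'|<L$, then $hs_j=s_k+O(1)$. So $k$ is large and positive, and $k\ne j$ forces $h\ge2$. Moreover $k=h^{1/3}j(1+o(1))$ as $j\to\infty$, uniformly in $h$. Therefore
$$s'_{k'}=hj^q\big(1-h^{q/3-1}+o(1)\big),\qquad s''_{k'}=hj^{q'}\big(1-h^{q'/3-1}+o(1)\big).$$
Both powers of $h$ in the brackets are at most $2^{-2/3}$. Hence $0<|s''_{k'}/s'_{k'}|\le Cj^{q'-q}$. As $k'$ ranges over a finite set, this is impossible for large $j$.
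\end{proof}

For large $j$ we have $s_j'\ne0$. So the Taylor series of $\om_1,\dots,\om_d,\mu_j,m_3$ are independent. By Lemma \ref{block}, on $K$ the divisors of the initial data of (B) are powers of $\ii g$, where
$$g=\om\cdot\ell+h\mu_j-\mu_k+\mu_{k'},\qquad|k|,|k'|\ne j .$$
For $h=0$ these are old divisors, which do not vanish. For $h\ne0$ the Taylor series of $g$ is non-zero by Lemma \ref{nonres}. Now use \eqref{transv} for the enlarged system and Lemma \ref{cantor}(ii), and discard one null set for each $j$. For almost every $p_*$ and all large $j$, the hypotheses of Theorem \ref{NM} hold.

We also need one bound which is uniform in $j$. For large $j$ and $k\in\bS^\perp\cup\{0\}$, either $|2s_j-s_k|\ge1$, or $k=2^{1/3}j(1+o(1))$ and $|2s_j'-s_k'|\ge cj^q$. Apply Lemma \ref{cantor}(ii) to the family indexed by $(\ell,j,k)$. For almost every $p_*$ there are $\gamma',\tau'$ such that, for all large $j$,
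\begin{equation}\label{second}
|\om\cdot\ell+2\mu_j-\mu_k|\ge\gamma'(|\ell|+j+|k|)^{-\tau'} .
\end{equation}
By \eqref{red} and $D_\bS^2=0$, the inverse of $\cL+2\ii\mu_j$ is then bounded by a power of $j$, with a finite loss of derivatives. From now on $p_*$ has all these properties.

\subsection{The frequencies to second order}

Choose $c_j$ so that $c_j\psi_j=\pa_x\phi_j$ at $p_*$, with $\phi_j$ as in Lemma \ref{wkb}(iii). By Theorem \ref{NM}(iii), $(p_*,0)$ is a density point of $\cG$. So every identity valid on $\cG$ holds for the Taylor series in $a$ at $p=p_*$. Write
$$v=v_0+av_1+\cdots,\qquad\eta=a\eta_1+\cdots,\qquad\lambda=\mu_j+a\lambda_1+a^2\lambda_2+\cdots .$$
Let $m_{q,n}$ be the coefficient of $a^n$ in the function $m_q$ of the new family. Let $\pa_x\chi_h$ be the coefficient of $e^{\ii h\theta}$ in $v_1$. Define the series in $1/k$
\begin{gather*}
\mathsf n(k)=-\big(\phi(-k),\ii\pa_x\phi(k)\big)=k+O(1),\\
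\mathcal E(k)=\big(\phi(-k),\,\eta_1\cdot\pa_\ph\pa_x\phi(k)+\cX_2(\chi_0,\phi(k))\big)=\sum_{q\le4}k^q\mathcal E_q(j).
\end{gather*}
Let $\mathsf n_j$ be given by the first formula with $\overline{\phi_j},\phi_j$ in place of $\phi(-k),\phi(k)$.

\begin{lemma}\label{order2}
One has $\lambda_1=0$, $\eta_1=O(j^4)$ and $\mathcal E_q(j)=O_q(j^4)$. Moreover, for every $M$,
\begin{align}
\mathsf n_j\lambda_2&=\sum_{q\ge-M}j^q\mathcal E_q(j)+Z'_j+O(j^{3-M}),\label{self}\\
\mathsf n(k)\sum_qk^qm_{q,2}&=\sum_qk^q\big(\mathcal E_q(j)+Z_j^{(q)}\big).\label{cross}
\end{align}
As $j\to\infty$, the numbers $Z_j'$ have the asymptotic expansion $Z'(j)$. The numbers $Z_j^{(q)}$ have as asymptotic expansion the coefficient of $k^q$ in $Z(k,j)$, expanded for $|k|>|j|$.
\end{lemma}

\begin{proof}
{\sc Order $a$.} The equation $G=0$ gives
$$(\cL+\mu_j\pa_\theta)v_1+\eta_1\cdot\pa_\ph u_0+\lambda_1\pa_\theta v_0=\tfrac12d^2X(u_0)[v_0,v_0].$$
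Pairing the first harmonic with $\overline{\phi_j}$ gives $\lambda_1=0$. The harmonics $0$ and $2$ are
$$\cL\pa_x\chi_0+\eta_1\cdot\pa_\ph u_0=-\cX_2(\phi_j,\overline{\phi_j}),\qquad L^{2\mu_j}\chi_2=-\tfrac12\cX_2(\phi_j,\phi_j).$$
In the first equation the phases cancel, so the right-hand side is $O(j^4)$ in every norm. The equation $\cF_0=0$ gives $\Pi'\pa_x\chi_0=0$, with the operator $\Pi'$ of the old torus. Applying $\Pi$ and Lemma \ref{block} we get $\eta_1=O(j^4)$. Then \eqref{red} and \eqref{inv} give $\pa_x\chi_0=O(j^4)$ in every norm. The bound on $\mathcal E_q$ follows.

\smallskip\noindent{\sc The exponent of the mode $j$.} At order $a^2$, the first harmonic of $G=0$ says that
$$\ii\lambda_2\pa_x\phi_j+\eta_1\cdot\pa_\ph\pa_x\phi_j+\cX_2(\chi_0,\phi_j)+\cX_2(\overline{\phi_j},\chi_2)+\tfrac12\cX_3(\phi_j,\phi_j,\overline{\phi_j})$$
lies in the range of $L^{\mu_j}$. Pair it with $\overline{\phi_j}$. The second and third terms give the sum in \eqref{self}, by Lemma \ref{wkb}(iii). By symmetry, the last two give
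$$Z_j':=\big(\overline{\cX_2(\phi_j,\phi_j)},\chi_2\big)+\tfrac12\big(\cX_3(\phi_j,\phi_j,\overline{\phi_j}),\overline{\phi_j}\big).$$
Truncate $-\frac12e^{2\ii\Theta_j}P^{-1}Q$ at a sufficiently negative degree and set $k=j$. The result solves the equation for $\chi_2$ up to an arbitrarily high power of $1/j$. By \eqref{second} it approximates $\chi_2$ to any order, up to a function of $\ph$ which plays no role. Hence $Z_j'\sim\frac12T(j,j)+\frac12C(j,j)$.

\smallskip\noindent{\sc The formal exponent.} Expand in $a$ the identity of Lemma \ref{wkb}(i) for the new family. The phase is a polynomial in $k$. So the Taylor coefficients $\phi^{(n)}$ of the formal solution belong to the space $\mathcal M$ of the old torus, with $\theta$ as an additional variable. By construction $\phi^{(0)}=\phi(k)$.

At order $a$, pair the harmonic $0$ with $\phi(-k)$. This gives $m_{q,1}=0$ for all $q$. With $\phi_{-j}=\overline{\phi_j}$, the harmonics $\pm1$ of $\phi^{(1)}$ solve
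\begin{equation}\label{pm}
L^{\mu(k)\pm\mu_j}\phi^\pm=-\cX_2(\phi(k),\phi_{\pm j}).
\end{equation}
At order $a^2$, the harmonic $0$ says that
$$\Big(\ii\sum_qk^qm_{q,2}+\eta_1\cdot\pa_\ph\Big)\pa_x\phi(k)+\cX_2(\chi_0,\phi(k))+\cX_3(\phi(k),\phi_j,\phi_{-j})+\sum_\pm\cX_2(\phi_{\mp j},\phi^\pm)$$
lies in the range of $L^{\mu(k)}$. Pairing with $\phi(-k)$ gives \eqref{cross}, with
$$\sum_qk^qZ_j^{(q)}:=\big(\cX_3(\phi(k),\phi_j,\phi_{-j}),\phi(-k)\big)+\sum_\pm\big(\overline{\cX_2(\phi(k),\phi_{\pm j})},\phi^\pm\big).$$
To find the asymptotics, truncate $-e^{\ii(\Theta_k+\Theta_j)}P^{-1}Q$ at total degree $-M$ and expand it in $1/k$. This element of $\mathcal M$ solves \eqref{pm}, with the sign $+$, up to an error. By the degree bounds in Section \ref{sec:kappa}, the error has degree at most $4$ in $k$, whatever $M$ is. Each of its coefficients is $O(j^{C-M})$ in each norm, with $C$ independent of $M$. By Lemma \ref{wkb}(ii), each coefficient of $\phi^+$ is approximated up to $O(j^{C'-M})$, with $C'$ independent of $M$. The same holds for $\phi^-$, with $-j$ in place of $j$. This gives the stated expansion of $Z_j^{(q)}$.
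\end{proof}

\subsection{Proof of Proposition \ref{step}}

The objects of the new family, at $a=0$, do not depend on $\theta$. By Theorem \ref{NM}(i) and (iii), the new functions $m_q(\cdot,0)$ have the same Taylor series at $p_*$ as the old ones, and the new $\kappa$ at $(p_*,0)$ equals the old one. So (N3) holds at $(p_*,0)$, and (N1) has already been checked. We show that (N2) holds at $(p_*,0)$ for all large $j$.

Let $\tilde W$ be the span of the Taylor series at $(p_*,0)$ of $\Omega_1,\dots,\Omega_{d+1}$ and of the new $m_q$. Suppose that $\dim\tilde W\le d+3$ for infinitely many $j$, and consider only such $j$. Restriction to $a=0$ maps $\tilde W$ onto $W+\R\mu_j$, and $\dim W\ge d+3$. Hence $\dim W=d+3$, $\mu_j\in W$, and the restriction is an isomorphism. Compose its inverse with the extraction of the coefficient of $a^2$ at $p=p_*$. We obtain a linear functional $\Lambda_j$ on $W$ such that
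$$\Lambda_j\om_i=\eta_{1,i},\qquad\Lambda_jm_q=m_{q,2},\qquad\Lambda_j\mu_j=\lambda_2 .$$
The space $W$ does not depend on $j$, and has a finite basis among the $\om_i$ and $m_q$. By Lemma \ref{order2}, $\|\Lambda_j\|=O(j^{n_2})$ for some $n_2\ge4$. We draw two conclusions.

First, $m_{q,2}=O_q(j^{n_2})$ with the {\em same} exponent for all $q$. By \eqref{cross}, the same is true of $Z_j^{(q)}$. The expansion of $Z_j^{(q)}$ contains the term $z_qj^{2-q}$. So $z_q=0$ whenever $2-q>n_2$, and only finitely many $z_q$ are non-zero.

Second, finitely many Taylor coefficients define a norm on $W$. So by \eqref{jets} the expansion $\mu_j\sim\sum j^qm_q$ holds in $W$. Applying $\Lambda_j$ gives
$$\lambda_2=\sum_{q\ge-M}j^qm_{q,2}+O(j^{n_2-M-1}).$$
Multiply by $\mathsf n_j\sim\mathsf n(j)$ and compare \eqref{self} with \eqref{cross}. The terms $\mathcal E_q(j)$ cancel, and for $M$ large we are left with
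$$Z_j'=\sum_{q\ge-M}j^qZ_j^{(q)}+o(1).$$
Equating the coefficients of $j^2$ gives $Z_2'(1)=\sum_qz_q$. By \eqref{finite} this means $\kappa=0$, contrary to (N3).

Thus (N1)--(N3) hold at $(p_*,0)$, and therefore near it. It remains to check that $u$ is an embedding for $a\ne0$. For each $\ph$ the operator $\cW$ is an isomorphism of the functions of zero average. It maps independent vectors of $\C^\bS$ to the $\pa_{\ph_i}u_0(\ph)$, and $e_{\pm j}$ to multiples of $\psi_{\pm j}(\ph)$. So $\pa_{\ph_i}u_0$, ${\rm Re}\,\psi_j$, ${\rm Im}\,\psi_j$ are linearly independent at each $\ph$. Now $u_0$ is an embedding and $v$ is $C^1$-close to $v_0$. Using injectivity of $u_0$ for distant $\ph,\ph'$, and a first order expansion for close ones, we get near $(p_*,0)$
$$\|u(\ph,\theta)-u(\ph',\theta')\|_{L^2}\ge c\big(|\ph-\ph'|+|a|\,|e^{\ii\theta}-e^{\ii\theta'}|\big).$$
This completes the proof.\qed

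\section{Proof of Theorem \ref{main}}

Call a parameter of an admissible family {\em typical} if the conclusion of Proposition \ref{step} holds at it.

\smallskip\noindent{\bf The first family.}
By Proposition \ref{base}, Theorem \ref{NM} applies to problem (A) at almost every $\nu_*$. The slice $\e=0$ of $\cG$ has density one at $\nu_*$. So the functions $m_q(\cdot,0)$ have the same Taylor series at $\nu_*$ as the analytic functions of Proposition \ref{base}. Conditions (N1)--(N3), with Taylor series in $\nu$ only, and the embedding property hold at $(\nu_*,0)$, hence nearby. Consequently, for small $\varrho$ and $0<\e\le\varrho$, the set of $\nu$ with $|\nu-\nu_*|\le\varrho$ and $(\nu,\e)\in\cG$ defines an admissible family for equation \eqref{eq}. Its relative measure in the ball tends to one as $\varrho\to0$, uniformly in $\e$.

For each $n\ge1$, Vitali's theorem gives finitely many disjoint such balls, of total measure at most $|\Xi|+1$, which cover $\Xi$ up to measure $1/n$ and in which the excluded proportion is at most $1/n$. Choose $\e_n$ decreasing to zero and smaller than their radii. By Theorem \ref{NM}(i) we may also require that, for $\e<\e_n$, the tori and frequencies on these balls are within $1/n$ of $q$ in $C^n$ and of $-\om^{kdv}$. For $\e_{n+1}\le\e<\e_n$ let $\Xi_\e$ be the set of typical parameters of these families which lie in $\Xi$, and put $\e_0=\e_1$. With Lemma \ref{block}, this proves (i).

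\smallskip\noindent{\bf Induction.}
Fix $\e$, $\nu\in\Xi_\e$, $s$ and $\delta$. Start from $u^{(0)}=u_\e$, $\om^{(0)}=\om_\e$. Suppose that $(u^{(n)},\om^{(n)})$ is the torus at a typical parameter $p_*$ of an admissible family with $d+n$ angles. Let $\delta_n>0$ be the smallest of the numbers
$$\delta,\qquad\min_{|\ph-\ph'|\ge1/(n+1)}\|u^{(n)}(\ph)-u^{(n)}(\ph')\|_{L^2},\qquad\min_{0<|\ell|_1\le n+1}\frac{|\om^{(n)}\cdot\ell|}{|\ell|_1}.$$
Apply Proposition \ref{step} with any large $j=j_{n+1}$. Since $(p_*,0)$ is a density point of $\cG$, there are typical parameters of new admissible families arbitrarily close to it. We can therefore choose one with
\begin{equation}\label{cauchy}
\|u^{(n+1)}-u^{(n)}\|_{C^{s+n}(\T^{d+n+1}\times\T)}+\max_{i\le d+n}|\om_i^{(n+1)}-\om_i^{(n)}|\le2^{-n-3}\min_{n'\le n}\delta_{n'} .
\end{equation}
This proves (iii).

\smallskip\noindent{\bf Passage to the limit.}
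Regard each $u^{(n)}$ as a map on $\T^d\times\T^\N$. By \eqref{cauchy} these maps converge uniformly, in every $C^{s'}(\T)$, to a continuous map $u_\infty$. Each component of $\om^{(n)}$ converges, which defines $\om_\infty$. The total change after step $n$ is at most $\delta_n/4$. In particular $\|u_\infty-u_\e\|_{C^s}\le\delta$.

If two points of $\T^d\times\T^\N$ are distinct, then for large $n$ their first $d+n$ coordinates are at distance at least $1/(n+1)$. Their images under $u_\infty$ are then at distance at least $\delta_n/2$, so $u_\infty$ is injective. Similarly, if $\ell\ne0$ has finite support, then $|\om_\infty\cdot\ell|\ge\frac34\delta_n|\ell|_1$ for large $n$. So $\om_\infty$ is rationally independent.

Finally, for every initial point $\ph$, the solutions $u^{(n)}(\ph+\om^{(n)}t)$ converge to $u_\infty(\ph+\om_\infty t)$ in every $C^{s'}(\T)$, locally uniformly in $t$. We can pass to the limit in the integrated form of \eqref{eq}. This proves (ii).\qed

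\end{document}
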